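\documentclass[11pt]{amsart}
\usepackage{latexsym,amssymb}

\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cal{\mathcal}
\def\Im{{\rm Im}\,}
\def\Re{{\rm Re}\,}
\def\tr{{\rm tr}\,}

\begin{document}

\title[Sabine's law]{Sabine's law for the eigenvalues of the wave equation with boundary damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the wave equation in a bounded Lipschitz domain of $\R^d$ with the boundary condition $\partial_\nu w+\gamma\partial_tw=0$. For $d\ge3$ and every bounded $\gamma\ge0$ we prove that its eigenvalues $\lambda_j$ obey the Weyl law and that the mean of the decay rates $\Im\lambda_j$ tends to the value given by the logarithmic form of Sabine's reverberation formula. If the data are piecewise smooth and the billiard flow is ergodic, then almost all decay rates tend to this value. For $d=2$ the same holds under a condition on $\gamma$, which for the stadium reads $\|\gamma\|_\infty<1$.
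\end{abstract}

\maketitle

\noindent{\bf Key words:} Boundary damping, Sabine's law, Weyl formula, ergodic billiards

\noindent{\bf MSC:} Primary 35P20, Secondary 35L05, 47B44, 81Q50

\section{Introduction and statement of results}

Throughout the paper $\Omega$ is a bounded connected open subset of $\R^d$, $d\ge2$, with Lipschitz boundary $\Gamma$ and outer unit normal $\nu$, and $\gamma\in L^\infty(\Gamma)$ is non-negative. The wave equation in $\Omega$ with the condition $\partial_\nu w+\gamma\partial_tw=0$ on $\Gamma$ is the basic model of a room with absorbing walls. Its modes are the solutions $w=e^{i\lambda t}u(x)$, where $\lambda\ne0$ and $0\neq u\in H^1(\Omega)$ satisfies
$$\left\{\begin{array}{lll}
(\Delta+\lambda^2)u=0&\mbox{in}&\Omega,\\
\partial_\nu u+i\lambda\gamma u=0&\mbox{on}&\Gamma.
\end{array}\right.\eqno{(1.1)}$$
These numbers $\lambda$ are the eigenvalues. We denote them by $\lambda_j$ and repeat them according to their algebraic multiplicity (see Section 3). They form a discrete subset of $\{\Im\lambda\ge0\}$, symmetric about the imaginary axis, and $\Im\lambda_j$ is the decay rate of the mode.

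Geometrical acoustics predicts the size of these rates. Suppose that a ray hits $\Gamma$ at $x$, and let $\xi\in\R^{d-1}$, $|\xi|<1$, be the tangential part of its direction. Its amplitude is then multiplied by
$$R(x,\xi)=\frac{\sqrt{1-|\xi|^2}-\gamma(x)}{\sqrt{1-|\xi|^2}+\gamma(x)}.\eqno{(1.2)}$$
Hence an equidistributed ray decays at the rate
$$\alpha=\frac{1}{d\,\omega_d|\Omega|}\int_\Gamma\int_{|\xi|<1}\log\frac1{|R(x,\xi)|}\,d\xi\,dS(x),\eqno{(1.3)}$$
where $\omega_d=|\{x\in\R^d:|x|<1\}|$. For $d=3$ the energy decay rate $2\alpha$ equals $|\Gamma|/(4|\Omega|)$ times the average of $\log|R|^{-2}$. This is Sabine's reverberation formula, in the logarithmic form going back to Eyring and Millington (see \cite{Ku}, and \cite{Jo} for the role of ergodicity). It is a statement about rays, and it raises two questions about the wave equation itself:

\medskip
(A) Is $\alpha$ the mean decay rate of the modes, whatever the shape of the room?

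\smallskip
(B) If the billiard flow is ergodic, do almost all modes decay at the rate $\alpha$?
\medskip

For a smooth damping term in the equation on a manifold without boundary, the analogous questions were answered by Sj\"ostrand \cite{Sj}, and large deviation bounds were added by Anantharaman \cite{An}. In that setting the damping is a lower order perturbation of a self-adjoint operator, and the Weyl law follows from the work of Markus and Matsaev \cite{MM}. For chaotic cavities with partially reflecting walls, the clustering in (B) was predicted by Nonnenmacher and Schenck \cite{NS}, and it was proved for damped quantum maps \cite{NS}, \cite{Sc}. For the problem (1.1), the closest result we know is due to Galkowski \cite{Ga}. For smooth strictly convex domains he bounds $\Im\lambda_j$ in terms of the extreme decay rates of rays. To our knowledge, (A) and (B) have remained open even for smooth data.

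The difficulty is that boundary damping is not of lower order. The coefficient $R$ vanishes at some angle of incidence wherever $0<\gamma\le1$, so the evolution cannot be reversed. Moreover, at a point where $\gamma=1$ the problem is not parameter-elliptic along any ray in $\C$, so the methods used for parameter-elliptic problems (e.g. \cite{BK}) do not even give the Weyl law. On an interval with $\gamma=1$ there are in fact no eigenvalues at all.

We answer both questions by adapting the method which Petkov and Vodev \cite{PV} developed, following \cite{CPV}, for counting interior transmission eigenvalues. They write the difference between a non-self-adjoint spectrum and a self-adjoint one as the divisor of a determinant on the boundary. The logarithm of this determinant is essentially of size $r^{d-1}$ at frequency $r$, one order below the Weyl term. We compute the corresponding term of order $r^{d-1}$ for (1.1) and find Sabine's formula as its jump across the real axis.

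Fix $0<\theta<\pi/2$. Let $\Lambda(r)$ be the family of the $\lambda_j$ with $|\lambda_j|\le r$ and $0\le\arg\lambda_j\le\theta$, and let $N(r)=\sharp\Lambda(r)$. Denote by $\mu_j^2$, $\mu_j\ge0$, the Neumann eigenvalues of $\Omega$. With $s_\pm=\max\{\pm s,0\}$, set
$$\tau_0=\frac{\omega_d|\Omega|}{(2\pi)^d},\qquad
\tau_1=\frac{\omega_{d-1}}{(2\pi)^{d-1}}\int_\Gamma(\gamma^2-1)_+^{\frac{d-1}2}dS,$$
$$\tau_2=\frac{\omega_{d-1}}{2(2\pi)^{d-1}}\int_\Gamma\Bigl(1-(1-\gamma^2)_+^{\frac{d-1}2}\Bigr)dS.$$
When $d=2$ we will use the condition that there is a smooth real vector field $X$ with
$$|X|<1\ \mbox{ on }\overline\Omega,\qquad\gamma\le X\cdot\nu\ \mbox{ a.e. on }\Gamma.\eqno{(1.4)}$$
It holds if $\Gamma$ is $C^1$ and $\|\gamma\|_\infty<1$. On any Lipschitz domain it holds if $\|\gamma\|_\infty$ is small enough. The first theorem answers (A).

\begin{Theorem}
For every $d\ge2$ we have, as $r\to\infty$,
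$$N(r)=\tau_0r^d+o(r^d).\eqno{(1.5)}$$
Suppose that $d\ge3$, or that $d=2$ and $(1.4)$ holds. Then
$$\lim_{r\to\infty}\frac1{N(r)}\sum_{\lambda_j\in\Lambda(r)}\Im\lambda_j=\alpha.\eqno{(1.6)}$$
Under the same assumption,
$$\sharp\{\lambda_j:\ |\lambda_j|\le r,\ \theta<\arg\lambda_j<\pi-\theta\}=\tau_1r^{d-1}+o(r^{d-1}),\eqno{(1.7)}$$
and for every $\chi\in C_0^\infty(0,\infty)$,
$$r^{1-d}\Bigl(\sum_{\arg\lambda_j\le\theta}\chi\Bigl(\frac{\Re\lambda_j}r\Bigr)-\sum_j\chi\Bigl(\frac{\mu_j}r\Bigr)\Bigr)\longrightarrow-\tau_2\int_0^\infty\chi(t)\,d(t^{d-1}).\eqno{(1.8)}$$
\end{Theorem}

To speak of billiards we assume that
$$\Gamma\mbox{ and }\gamma\mbox{ are }C^\infty\mbox{ outside a closed set }\Sigma\subset\Gamma\mbox{ of surface measure zero.}\eqno{(1.9)}$$
For almost every $(x,\omega)\in\Omega\times{\mathbb S}^{d-1}$ we can then define
$$a_T(x,\omega)=\frac1T\sum_i\log\frac1{|R(x_i,\xi_i)|},$$
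the sum being over the reflections during the time $[0,T]$ of the unit speed billiard trajectory issued from $(x,\omega)$. Let $\langle\cdot\rangle$ denote the mean over $\Omega\times{\mathbb S}^{d-1}$. As $T\to\infty$, $a_T$ converges in $L^1$ to a flow invariant function $a_\infty$ with $\langle a_\infty\rangle=\alpha$ (see Section 4). The second theorem answers (B).

\begin{Theorem}
Suppose that $(1.9)$ holds, and also $(1.4)$ if $d=2$. Then for every $\beta\ge0$ and both signs,
$$\limsup_{r\to\infty}\frac1{N(r)}\sum_{\lambda_j\in\Lambda(r)}(\Im\lambda_j-\beta)_\pm\le\langle(a_\infty-\beta)_\pm\rangle.\eqno{(1.10)}$$
In particular, for every $\varepsilon>0$ all but $o(r^d)$ of the $\lambda_j\in\Lambda(r)$ satisfy
$${\rm ess\,inf}\,a_\infty-\varepsilon\le\Im\lambda_j\le{\rm ess\,sup}\,a_\infty+\varepsilon.$$
If the billiard flow is ergodic, then
$$\lim_{r\to\infty}\frac1{N(r)}\sum_{\lambda_j\in\Lambda(r)}|\Im\lambda_j-\alpha|=0.\eqno{(1.11)}$$
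\end{Theorem}

For example, (1.11) holds for the Bunimovich stadium \cite{Bu} with any piecewise smooth $\gamma\ge0$ such that $\|\gamma\|_\infty<1$. The constant in (1.7) is the one found by Petkov \cite{P} for the exterior problem with smooth data and $\min\gamma>1$. We do not know whether (1.4) can be dropped when $d=2$, and we make no claim about (1.8) for discontinuous $\chi$.

Theorem 1.1 also limits the efficiency of boundary damping. If the energy of every solution is ${\cal O}(e^{-2\beta t})$, then $\beta\le\alpha$ by (1.6). For $d=3$,
$$\alpha=\frac1{2|\Omega|}\int_\Gamma\Bigl(\gamma+\frac{1-\gamma^2}2\log\Bigl|\frac{1+\gamma}{1-\gamma}\Bigr|\Bigr)dS.$$
The integrand has the maximum $1/\gamma_*$, where $\gamma_*=0.8335\ldots$ solves $\gamma_*\,{\rm artanh}\,\gamma_*=1$. Thus $\beta<\frac35|\Gamma|/|\Omega|$ for every Lipschitz room and every choice of $\gamma$.

The proofs go as follows. Off the real axis, (1.1) is equivalent to an equation $(I-K(\lambda))f=0$ on $\Gamma$, where $K$ is a weighted Neumann-to-Dirichlet map. In Section 2 we find the asymptotics of traces of products of such operators. In Section 3 we deduce an upper bound $v(z)$ for the limits of $r^{1-d}\log|g(rz)|$, where $g$ is a regularized determinant of $I-K$. In \cite{PV} the lower bound for the determinant comes from an eigenvalue-free region, and we have no such region. We show instead that the difference between any limit and $v$ is a non-positive subharmonic function in the upper half-plane. By scaling it vanishes to order $d-1$ at the origin, so by Hopf's lemma it is zero if $d\ge3$ (Proposition 3.4). Green's formula then gives Theorem 1.1. In Section 4 we bound the number of slowly decaying modes by means of Gaussian beams. Since the mean decay rate is known, this also bounds the number of rapidly decaying modes, and the evolution never has to be reversed.

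\section{The Neumann-to-Dirichlet map at high frequencies}

Let $H\ge0$ be the Neumann Laplacian in $\Omega$, which we also regard as a map $H^1(\Omega)\to H^1(\Omega)^*$. Define $b:H^1(\Omega)\to L^2(\Gamma)$ by $bu=\sqrt\gamma\,u|_\Gamma$. We use three standard facts about Lipschitz domains. The first is the Weyl law $\sharp\{\mu_j\le r\}=\tau_0r^d+o(r^d)$. The second is the trace theorem $H^1(\Omega)\to H^{1/2}(\Gamma)$, together with the inequality
$$\|bu\|^2\le C\left(r^{-1}\|\nabla u\|^2+r\|u\|^2\right),\quad r\ge1.\eqno{(2.1)}$$
The third is the bound for the kernel of $e^{-tH}$ (\cite{Da}, Section 3.2),
$$0\le p_t(x,y)\le C\max\{1,t^{-d/2}\}e^{-|x-y|^2/Ct}.\eqno{(2.2)}$$

We write $\|\cdot\|_p$ for the Schatten norms. For a continuous function $\psi$ on $[0,\infty)$ put $|\psi|_j=\sup(1+s)^j|\psi(s)|$. If $|\psi|_1<\infty$ and $r\ge1$, set
$$A_r(\psi)=r^{-1}b\,\psi(H/r^2)\,b^*,\qquad
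q_\psi(x,\xi)=\frac{\gamma(x)}\pi\int_\R\psi(|\xi|^2+t^2)dt.$$
Here $A_r(\psi)$ acts on $L^2(\Gamma)$, and $q_\psi$ is a function on $\Gamma\times\R^{d-1}$. We equip the latter space with the measure $d\sigma=(2\pi)^{1-d}dS(x)d\xi$.

\begin{lemma}
We have
$$\|A_r(\psi)\|\le C|\psi|_1,\qquad\|A_r(\psi)\|_d\le Cr^{\frac{d-1}d}|\psi|_1,\eqno{(2.3)}$$
$$\|A_r(\psi)\|_1\le Cr^{d-1}|\psi|_d.\eqno{(2.4)}$$
If $\psi=0$ on $[0,M^2]$, $M\ge1$, then $(2.3)$ holds with $CM^{-1/d}$ in place of $C$.
\end{lemma}

{\it Proof.} Let $B_r=r^{1/2}b(H+r^2)^{-1/2}$. By (2.1), $\|B_r\|\le C$. The singular values of the embedding $H^{1/2}(\Gamma)\to L^2(\Gamma)$ are ${\cal O}(j^{-1/(2d-2)})$, as one sees in Lipschitz charts. Hence those of $B_r$ satisfy
$$s_j(B_r)^2\le C\min\{1,rj^{-1/(d-1)}\},$$
and $\|B_r\|_{2d}^{2d}\le Cr^{d-1}$. Since $A_r(\psi)=B_rSB_r^*$ with $\|S\|\le|\psi|_1$, we get (2.3). The last assertion follows from (2.3), because $A_r(\psi)=MA_{Mr}(\psi(M^2\cdot))$ and $|\psi(M^2\cdot)|_1\le2M^{-2}|\psi|_1$ for such $\psi$. Finally, $\|A_r(\psi)\|_1$ is at most $r^{-1}|\psi|_d$ times
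$$\|b(1+H/r^2)^{-d/2}\|_2^2=\int_0^\infty\frac{t^{d-1}e^{-t}}{(d-1)!}\int_\Gamma\gamma(x)p_{t/r^2}(x,x)\,dS\,dt,$$
which is ${\cal O}(r^d)$ by (2.2).
\eproof

The next proposition says that $q_\psi$ serves as a principal symbol. Its proof uses tangent planes at almost every point, in the spirit of Brown's work on the heat trace \cite{Br}.

\begin{prop}
Let $|\psi_i|_1<\infty$ for $1\le i\le m$. Suppose that $m\ge d$, or that $|\psi_i|_{d+1}<\infty$ for some $i$. Then
$$\lim_{r\to\infty}r^{1-d}\,\tr\bigl(A_r(\psi_1)\cdots A_r(\psi_m)\bigr)=\int q_{\psi_1}\cdots q_{\psi_m}\,d\sigma.\eqno{(2.5)}$$
\end{prop}

{\it Proof.} Multiply each $\psi_i$ by a cutoff with values in $[0,1]$, equal to $1$ on $[0,M^2]$. By Lemma 2.1 and H\"older's inequality, the normalized trace changes by $o(1)$ as $M\to\infty$, uniformly in $r$. So does the integral, by dominated convergence, since $|q_\psi|\le C|\psi|_j(1+|\xi|)^{1-2j}$. We may thus assume that the $\psi_i$ have compact support. Approximating $e^s\psi_i(s)$ uniformly by polynomials in $e^{-s}$ and using (2.3), (2.4), we reduce to the case $\psi_i(s)=e^{-t_is}$, $t_i>0$.

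For $x\in\Gamma$ let $\Omega_r=r(\Omega-x)$ and $\gamma_r(Y)=\gamma(x+Y/r)$. The Neumann heat kernel of $\Omega_r$ is
$$p^r_t(Y,Y')=r^{-d}p_{t/r^2}(x+Y/r,x+Y'/r).$$
The normalized trace equals $\int_\Gamma\gamma(x)I_r(x)dS(x)$, where
$$I_r(x)=\int_{(\partial\Omega_r)^{m-1}}p^r_{t_1}(0,Y_2)\,p^r_{t_2}(Y_2,Y_3)\cdots p^r_{t_m}(Y_m,0)\prod_{i=2}^m\gamma_r(Y_i)dS(Y_i).$$
By (2.2), $I_r(x)$ is bounded, and the part of the integral where $\max|Y_i|>L$ tends to zero as $L\to\infty$, uniformly in $r$ and $x$.

Write $\Gamma$ locally as the graph of a Lipschitz function $\phi$. Almost every $x$ corresponds to a point at which $\phi$ is differentiable and which is a Lebesgue point of $\gamma\sqrt{1+|\nabla\phi|^2}$. Fix such an $x$. The graphs $\partial\Omega_r$ converge locally uniformly to a hyperplane, which bounds a half-space $\Omega_\infty$.

After a bi-Lipschitz flattening and an even reflection, the kernels $p^r$ solve uniformly parabolic equations in divergence form. By (2.2) and the H\"older estimate of Nash and Moser \cite{Mo}, they are equicontinuous up to the boundary, locally in $t>0$, $Y$, $Y'$. To identify their limit, let $f\in C_0^\infty(\Omega_\infty)$. The solutions of the Neumann heat equation in $\Omega_r$ with initial value $f$ are bounded in $L^2((0,T);H^1(\Omega_r))$. Passing to the limit in the weak formulation, with test functions in $C_0^\infty([0,T)\times\R^d)$, we see that they converge weakly to the unique solution in $\Omega_\infty$. Hence $p^r$ converges locally uniformly to the Neumann heat kernel of $\Omega_\infty$.

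On $\partial\Omega_\infty$ this kernel is twice the free one, so it is the kernel of the Fourier multiplier
$$(\pi t)^{-1/2}e^{-t|\xi|^2}=\frac1\pi\int_\R e^{-t(|\xi|^2+s^2)}ds.$$
In the graph coordinates the densities of $\gamma_rdS$ converge in $L^1_{loc}$ to the density of $\gamma(x)dS$ on $\partial\Omega_\infty$. Therefore
$$\gamma(x)I_r(x)\to(2\pi)^{1-d}\int q_{\psi_1}(x,\xi)\cdots q_{\psi_m}(x,\xi)\,d\xi,$$
and (2.5) follows by dominated convergence.
\eproof

The weighted Neumann-to-Dirichlet map is the operator
$$K(\lambda)=-i\lambda\,b(H-\lambda^2)^{-1}b^*.$$
It is meromorphic in $\C$, with real poles and finite rank principal parts. By the spectral theorem, $K(iy)\ge0$ for $y>0$, and $\Re K(\lambda)\le0$ for $\Im\lambda<0$. For $z\notin\R$ we have $K(rz)=A_r(\psi_z)$ with $\psi_z(s)=-iz/(s-z^2)$. The corresponding symbol is
$$k(x,\xi,z)=-iz\gamma(x)(|\xi|^2-z^2)^{-1/2},$$
with the principal square root. As a parametrix in the elliptic zone we take
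$$\widetilde K_r(z)=A_r(\widetilde\psi_z),\qquad\widetilde\psi_z(s)=-iz\sum_{j=0}^{d-1}\frac{(1+z^2)^j}{(1+s)^{j+1}},$$
and we denote its symbol by $\widetilde k$. Both are polynomials in $z$, and
$$\psi_z-\widetilde\psi_z=(1+z^2)^d(1+s)^{-d}\psi_z.$$
For $z$ in a compact subset of $\C\setminus\{0\}$ it follows that
$$|\widetilde\psi_z|_1\le C,\qquad|\psi_z|_1+|\psi_z-\widetilde\psi_z|_{d+1}\le\frac C{|\Im z|}.\eqno{(2.6)}$$

We will also need the identities $k(\bar z)=-\overline{k(z)}$, $\widetilde k(\bar z)=-\overline{\widetilde k(z)}$ and
$$1-k^2=\frac{|\xi|^2-(1-\gamma^2)z^2}{|\xi|^2-z^2}.\eqno{(2.7)}$$
For bounded $z$ and $\xi$ the two functions $(1\pm k)(|\xi|^2-z^2)^{1/2}$ are bounded, and their product is the numerator in (2.7). Thus
$$\bigl|\log|1\pm k|\bigr|\le C+\Bigl|\log\bigl||\xi|^2-z^2\bigr|\Bigr|+\Bigl|\log\bigl||\xi|^2-(1-\gamma^2)z^2\bigr|\Bigr|.\eqno{(2.8)}$$
The right-hand side is bounded in $L^2(\{|\xi|\le M\},d\sigma)$ for each $M$, uniformly for bounded $z$.

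\section{Analysis of the boundary determinant}

The problem (1.1) means that $P(\lambda)u=0$, where
$$P(\lambda)=P_0(\lambda)+i\lambda b^*b,\qquad P_0(\lambda)=H-\lambda^2.$$
These are entire families of Fredholm operators $H^1(\Omega)\to H^1(\Omega)^*$ of index zero. Since
$$\Im\bigl(\bar\lambda\,(P(\lambda)u,u)\bigr)=|\lambda|^2\|bu\|^2-\Im\lambda\,\bigl(\|\nabla u\|^2+|\lambda|^2\|u\|^2\bigr),$$
$P(\lambda)$ is invertible for $\Im\lambda<0$, and hence outside a discrete set.

For a finitely meromorphic Fredholm family $F$, invertible in a punctured neighborhood of $\lambda_0$, put
$${\rm ind}_{\lambda_0}F=\tr\frac1{2\pi i}\int_{|\lambda-\lambda_0|=\varepsilon}F(\lambda)^{-1}F'(\lambda)d\lambda,\quad0<\varepsilon\ll1.$$
By \cite{GS}, this integer is additive under products. It is the order of $\det F$ at $\lambda_0$ when $F-I$ is a trace class family, and it is the total length of a canonical system of Jordan chains when $F$ is holomorphic. The multiplicity of an eigenvalue $\lambda_0$ is by definition ${\rm ind}_{\lambda_0}P$.

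Let $\ell(\zeta)=\sum_{l=1}^{d-1}\zeta^l/l$ and $e(\zeta)=(1-\zeta)\exp\ell(\zeta)$, so that $e(\zeta)=1+{\cal O}(\zeta^d)$ at the origin. We use two determinants,
$$g(\lambda)=\det e(K(\lambda)),\qquad g_r(z)=\det\Bigl((I-K(rz))\exp\ell(\widetilde K_r(z))\Bigr).$$
The first is holomorphic in $\C\setminus\R$ and does not depend on $r$. The second is the analogue of the determinant of \cite{PV}. It is meromorphic in $\C$, because $e(\widetilde K_r)-I$ and $K(rz)-\widetilde K_r(z)$ are trace class. For $z\notin\R$,
$$g_r(z)=g(rz)\exp\tr\bigl(\ell(\widetilde K_r(z))-\ell(K(rz))\bigr).\eqno{(3.1)}$$

\begin{lemma}
The order of $g_r$ at a point $z$ equals ${\rm ind}_{rz}P-{\rm ind}_{rz}P_0$. In particular, the zeros of $g$ are the non-real eigenvalues, with the same multiplicities.
\end{lemma}

{\it Proof.} The two Schur complements of the matrix
$$\begin{pmatrix}P_0(\lambda)&-i\lambda b^*\\ b&I\end{pmatrix}$$
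are $P(\lambda)$ and $I-K(\lambda)$. Hence $P\oplus I$ and $P_0\oplus(I-K)$ differ by triangular factors with identities on the diagonal. For these factors, and for $\exp\ell(\widetilde K_r)$, the number ind vanishes. The lemma follows by additivity.
\eproof

The expected limit of $r^{1-d}\log|g(rz)|$ is
$$v(z)=\int\log|e(k(x,\xi,z))|\,d\sigma,\quad z\notin\R.$$
The integrand is ${\cal O}(|\xi|^{-d})$ for large $\xi$. Together with (2.8), this shows that $v$ is continuous and that $\Delta v$ may be computed under the integral sign in the sense of distributions. Also, $v$ is homogeneous of degree $d-1$. By (2.7), for $\xi\ne0$ the function $z\mapsto1-k$ has a non-real zero only if $\gamma(x)>1$, namely the simple zero $i|\xi|(\gamma^2-1)^{-1/2}$. Consequently
$$\frac1{2\pi}\Delta v\ \mbox{ is the measure }\tau_1\,d(y^{d-1})\mbox{ on the half-axis }\{iy:y>0\}.\eqno{(3.2)}$$

\begin{lemma}
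For non-real $z$ in a compact subset of $\C\setminus\{0\}$ and $r\ge1$ we have
$$\log|g(rz)|\le\frac{Cr^{d-1}}{|\Im z|^d},\qquad\log|g_r(z)|\le\frac{Cr^{d-1}}{|\Im z|^d}.\eqno{(3.3)}$$
If $\Im z<0$, the absolute values of the logarithms satisfy the same bounds. Moreover, for every $z\notin\R$,
$$\limsup_{r\to\infty}r^{1-d}\log|g(rz)|\le v(z).\eqno{(3.4)}$$
The limit exists and equals $v(z)$ if $\|(I-K(rz))^{-1}\|$ is bounded for large $r$, in particular if $\Im z<0$.
\end{lemma}

{\it Proof.} Write $K=K(rz)$. We have $\log|\det e(K)|\le C\|K\|_d^d$ (\cite{Si}, Chapter 9). If $\Im z<0$, then $\|(I-tK)^{-1}\|\le1$ for $0\le t\le1$, and the formula
$$\frac d{dt}\log\det e(tK)=-t^{d-1}\tr\bigl(K^d(I-tK)^{-1}\bigr)$$
gives $\bigl|\log|\det e(K)|\bigr|\le\|K\|_d^d$. By Lemma 2.1 and (2.6),
$$\|K\|_d^d\le Cr^{d-1}|\Im z|^{-d},\qquad\|K^l-\widetilde K_r^l\|_1\le Cr^{d-1}|\Im z|^{-l}.$$
In view of (3.1), this proves the assertions about (3.3).

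Now fix $z$ and put $W=e(K)^*e(K)-I$, $w=|e(k)|^2-1$. Then $|g(rz)|^2=\det(I+W)$, $-1\le W\le C$ and $\|W\|_1\le Cr^{d-1}$. For $m\ge1$ the operator $W^m$ is a series of products of at least $d$ factors $K$ or $K^*=A_r(\overline{\psi_z})$. A product of $j\ge d$ factors has trace norm at most $C^jr^{d-1}$, and $e$ is entire. So Proposition 2.2 can be applied termwise, and $r^{1-d}\tr W^m\to\int w^md\sigma$.

For $0<\varepsilon<1$ let $f_\varepsilon(s)=\log\max\{1+s,\varepsilon\}$. Approximating the continuous function $f_\varepsilon(s)/s$ uniformly by polynomials, we obtain
$$2r^{1-d}\log|g(rz)|\le r^{1-d}\tr f_\varepsilon(W)\longrightarrow\int f_\varepsilon(w)d\sigma.$$
Letting $\varepsilon\to0$ gives (3.4). If $(I-K)^{-1}$ is uniformly bounded, then $I+W\ge c>0$, and the inequality above is an equality for all small $\varepsilon$.
\eproof

Let $\C_+=\{\Im z>0\}$. We will repeatedly use the following compactness theorem (\cite{Ho}, Theorem 4.1.9). If a sequence of subharmonic functions on a connected open set is locally uniformly bounded above, then either it tends to $-\infty$ locally uniformly, or a subsequence converges in $L^1_{loc}$ to a subharmonic function. The next lemma, of Phragm\'en--Lindel\"of type, replaces the eigenvalue-free region.

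\begin{lemma}
Let $\rho>1$, let $U\not\equiv-\infty$ be subharmonic in $\C_+$, and let $V$ be continuous in $\C_+$ and homogeneous of degree $\rho$. Suppose that the functions $U_r(z)=r^{-\rho}U(rz)$, $r\ge1$, are locally uniformly bounded above. Suppose also that every $L^1_{loc}$ limit point of $U_r-V$ as $r\to\infty$ is a non-positive subharmonic function. Then $U_r\to V$ in $L^1_{loc}(\C_+)$.
\end{lemma}

{\it Proof.} Let $D=\{|z-i|\le1/2\}$ and $m(r)=\int_D(V-U_r)$. The function $m$ is continuous, and for $s>0$, $sr\ge1$,
$$\int_D(V-U_r)(s\,\cdot)=s^\rho m(sr).\eqno{(3.5)}$$
Let $M=\limsup_{r\to\infty}m(r)$. If $M\le0$, every sequence $U_{r_n}$ with $r_n\to\infty$ has a convergent subsequence. Every limit point of $U_r-V$ then vanishes on $D$, and hence everywhere by the maximum principle. So it suffices to exclude $M>0$.

If $M>0$, there is a subharmonic function $w\le0$ in $\C_+$ such that
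$$\int_Dw=-1,\qquad\int_Dw(s\,\cdot)\ge-s^\rho,\quad0<s<1.\eqno{(3.6)}$$
Indeed, if $M<\infty$, choose $r_n\to\infty$ with $m(r_n)\to M$, and take a limit point of $(U_{r_n}-V)/M$. If $M=\infty$, let $r_n$ maximize $m$ on $[1,n]$. Then $r_n\to\infty$ and $m(r_n)\to\infty$. The subharmonic functions $U_{r_n}/m(r_n)$ are locally bounded above by $o(1)$, and their integrals over $D$ tend to $-1$. We take a limit point of these functions. In both cases (3.6) follows from (3.5).

By the maximum principle $w<0$, so $w\le-c<0$ on $D$. Comparison with the Green function gives
$$w(z)\le c_1\log\Bigl|\frac{z-i}{z+i}\Bigr|,\quad z\in\C_+\setminus D,$$
with $c_1>0$. Hence $\int_Dw(s\,\cdot)\le-c_2s$ for small $s$, with $c_2>0$. This contradicts (3.6), since $\rho>1$.
\eproof

\begin{prop}
For every $d\ge2$, $r^{-d}\log|g(rz)|\to0$ in $L^1_{loc}(\C\setminus\R)$. If $d\ge3$, or if $d=2$ and $(1.4)$ holds, then
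$$r^{1-d}\log|g(rz)|\to v(z)\quad\mbox{in }L^1_{loc}(\C\setminus\R).\eqno{(3.7)}$$
\end{prop}

{\it Proof.} In the lower half-plane both assertions follow from Lemma 3.2. In $\C_+$ we have $g\not\equiv0$, since the eigenvalues are discrete. The first assertion then follows from (3.3) and Lemma 3.3 with $\rho=d$, $V=0$.

Let $v_\infty$ be a limit point of $r^{1-d}\log|g(rz)|$ in $L^1_{loc}(\C_+)$. By (3.4), $v_\infty\le v$. We claim that $v_\infty-v$ is subharmonic. Let $\kappa_j(y)$ be the eigenvalues of $K(iy)\ge0$, and let $n(y)=\sharp\{j:\kappa_j(y)>1\}$. By Proposition 2.2 the moments of the measures $y^{1-d}\sum\kappa_j(y)^d\delta_{\kappa_j(y)}$ converge, and these measures are supported in a fixed interval. The symbol $k(x,\xi,i)=\gamma(x)(1+|\xi|^2)^{-1/2}$ equals $1$ only on a null set. Therefore
$$y^{1-d}n(y)\to\sigma\bigl(\{k(x,\xi,i)>1\}\bigr)=\tau_1.$$
The $\kappa_j(y)$ are continuous. So $n$ can change only at points where $iy$ is an eigenvalue of (1.1), and then by at most $\dim\ker(I-K(iy))=\dim\ker P(iy)$. Hence for $0<y_1<y_2$ the segment $[iry_1,iry_2]$ contains at least
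$$n(ry_2)-n(ry_1)=\tau_1(y_2^{d-1}-y_1^{d-1})r^{d-1}+o(r^{d-1})$$
zeros of $g$. Passing to the limit and using (3.2), we get $\Delta v_\infty\ge\Delta v$, which proves the claim.

If $d\ge3$, (3.7) now follows from Lemma 3.3 with $\rho=d-1$, $V=v$. Suppose that (1.4) holds and let $\kappa=\max_{\overline\Omega}|X|<1$. Then
$$y\|bu\|^2\le y\int_\Omega{\rm div}\,(X|u|^2)dx\le\kappa\bigl(\|\nabla u\|^2+y^2\|u\|^2\bigr)+Cy\|u\|^2,$$
so $\|K(iy)\|\le\kappa+C/y$. By (2.3), $\|K(rz)\|\le(1+\kappa)/2$ for $z$ in a fixed neighborhood of $i$ and large $r$. In this neighborhood $r^{1-d}\log|g(rz)|\to v(z)$ by Lemma 3.2. Thus every sequence $r_n\to\infty$ gives a limit point $v_\infty$, and $v_\infty-v$ vanishes near $i$. By the maximum principle it vanishes in $\C_+$.
\eproof

To reach the real axis we need two known facts from potential theory. The argument for the first is due to Domar \cite{Do}.

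\begin{lemma}
Let $D$ be an open disc centered on $\R$, let $D'$ be a smaller concentric disc, and let $D_+=D\cap\C_+$.

{\rm(a)} The subharmonic functions $U$ in $D$ satisfying $U\le C_0|\Im z|^{-d}$ are uniformly bounded above in $D'$.

{\rm(b)} A family of non-negative superharmonic functions in $D_+$ which is bounded in $L^1_{loc}(D_+)$ is bounded in $L^{3/2}(D'\cap\C_+)$.
\end{lemma}

{\it Proof.} (a) Let $U(z_0)\ge L$, where $z_0\in D'$ and $L$ is large. The set $\{U>L/2\}$ lies in a strip of width $CL^{-1/d}$. It therefore fills less than a quarter of the disc with center $z_0$ and radius $C_1L^{-1/d}$, if $C_1$ is large. By the sub-mean value inequality this disc contains a point where $U\ge2L$. Iterating, we find that $U$ is unbounded above within distance $C_2L^{-1/d}$ of $z_0$. This is impossible if that distance is less than ${\rm dist}(D',\partial D)$.

(b) Map $D_+$ conformally onto the unit disc. The map extends conformally across $D\cap\R$. By the Riesz representation, a non-negative superharmonic function in the unit disc is a superposition, with positive weights, of the functions
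$$\frac1{1-|\zeta|}\log\Bigl|\frac{1-\bar\zeta z}{z-\zeta}\Bigr|,\quad|\zeta|<1,\qquad\frac{1-|z|^2}{|z-\zeta|^2},\quad|\zeta|=1.$$
Their $L^{3/2}$ norms are bounded above, and their integrals over $\{|z|<1/2\}$ are bounded below by a positive constant. Now apply Minkowski's inequality.
\eproof

{\it Proof of Theorem $1.1$.} Put $z_j=\lambda_j/r$. Let $D$ be any disc centered on $\R$ whose closure lies in $\{\Re z>0\}$. By Lemma 3.1 the function
$$r^{-d}\log|g_r(z)|+r^{-d}\sum_{\mu_j/r\in D}\log|z-\mu_j/r|$$
is subharmonic in $D$, with Riesz measure $r^{-d}\sum\delta_{z_j}$. It is locally uniformly bounded above, by (3.3) and Lemma 3.5(a). By Proposition 3.4, (3.1) and the Weyl law for $H$, it converges in $L^1_{loc}(D\setminus\R)$ to the logarithmic potential of the measure $\tau_0\,d(t^d)$ on $D\cap\R$. By compactness it converges in $L^1_{loc}(D)$. Therefore
$$r^{-d}\sum_j\delta_{z_j}\longrightarrow\tau_0\,d(t^d)\quad\mbox{weakly in }\{\Re z>0\},\eqno{(3.8)}$$
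the limit being carried by the positive half-axis. Evaluating on the set $\{1/2<|z|\le1,\ |\arg z|\le\theta\}$ gives the asymptotics of $N(r)-N(r/2)$. Summation over dyadic scales gives (1.5).

From now on we assume that $d\ge3$ or that (1.4) holds. Taking the Laplacian in (3.7), using (3.2) and summing over dyadic scales, we get (1.7). Next, Proposition 2.2 applies to the trace in (3.1), since $K^l-\widetilde K_r^l$ is a sum of products containing the factor $K-\widetilde K_r$. Hence
$$r^{1-d}\log|g_r(z)|\to G(z):=\int\bigl(\log|1-k|+\Re\ell(\widetilde k)\bigr)d\sigma\quad\mbox{in }L^1_{loc}(\C\setminus\R).\eqno{(3.9)}$$
The integrand is ${\cal O}(|\xi|^{-d})$ for large $\xi$, uniformly for bounded $z$.

Consider in $\C_+$ the function
$$u_r(z)=r^{1-d}\log\Bigl|g_r(z)\big/\,\overline{g_r(\bar z)}\Bigr|.$$
The real zeros and poles cancel in the quotient. So the quotient is holomorphic near $\overline{\C_+}$ and has modulus one on $\R$, and its zeros are the non-real $z_j$. By (3.9), $u_r$ converges in $L^1_{loc}(\C_+)$ to
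$$u(z)=G(z)-G(\bar z)=\int\Bigl(\log\Bigl|\frac{1-k}{1+k}\Bigr|+\Re\bigl(\ell(\widetilde k)-\ell(-\widetilde k)\bigr)\Bigr)d\sigma,$$
which is harmonic in the open first quadrant.

Let $z\to t>0$ from $\C_+$. The limit of $\widetilde k$ is purely imaginary, so the odd polynomial $\ell(\widetilde k)-\ell(-\widetilde k)$ contributes nothing. The limit of $k$ is purely imaginary for $|\xi|>t$, and it equals $t\gamma(t^2-|\xi|^2)^{-1/2}$ for $|\xi|<t$. By (2.8) we may pass to the limit under the integral sign. Thus $u$ is continuous up to the positive half-axis, and
$$u(t)=\int_{|\xi|<t}\log|R(x,\xi/t)|\,d\sigma=-2\pi d\,\tau_0\alpha\,t^{d-1}.\eqno{(3.10)}$$

The function $\max\{u_r,0\}$, extended by zero to the lower half-plane, is subharmonic. By Lemma 3.2 and Lemma 3.5(a), applied in a larger disc, $u_r\le C$ in $D_+$. Lemma 3.5(b), applied to $C-u_r$, shows that the $u_r$ are uniformly integrable up to the real axis. Hence
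$$u_r\to u\quad\mbox{in }L^1(Z\cap\C_+)\mbox{ for every compact }Z\subset\{\Re z>0\}.\eqno{(3.11)}$$
Let $\varphi\in C_0^\infty(\{\Re z>0\})$ and write $y=\Im z$. Green's formula, applied first to $u_r$ and then to $u$, gives
$$2\pi r^{1-d}\sum_j\varphi(z_j)\Im z_j=\int_{\C_+}u_r\,\Delta(y\varphi)\longrightarrow\int_{\C_+}u\,\Delta(y\varphi)=-\int_0^\infty u(t)\varphi(t)dt.$$
In the last step we used that $y|\nabla u|\to0$ locally uniformly as $y\to0$, which holds because $u$ is harmonic and continuous up to the axis. By (3.10) we conclude that
$$r^{-d}\sum_j\Im\lambda_j\,\delta_{z_j}\longrightarrow\alpha\tau_0\,d(t^d)\quad\mbox{weakly in }\{\Re z>0\}.\eqno{(3.12)}$$
Dyadic summation gives $\sum_{\Lambda(r)}\Im\lambda_j=\alpha\tau_0r^d+o(r^d)$, which proves (1.6).

It remains to prove (1.8). Let $s_r(z)=r^{1-d}\log|g_r(z)g_r(\bar z)|$ and $s(z)=G(z)+G(\bar z)$. In $\C_+$ we have $s_r=u_r+2r^{1-d}\log|g_r(\bar z)|$. By (3.9), (3.11) and Lemma 3.2, $|y|^ds_r\to|y|^ds$ in $L^1_{loc}(\{\Re z>0\})$. Take
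$$\varphi(t+iy)=\chi_0(y)\sum_{l=0}^d\frac{(-1)^l}{(2l)!}\chi^{(2l)}(t)y^{2l},$$
where $\chi_0$ is an even cutoff, equal to $1$ near $0$, such that ${\rm supp}\,\varphi\subset\{|\arg z|<\theta\}$. Then $\Delta\varphi={\cal O}(y^{2d})$, and by Lemma 3.1
$$2r^{1-d}\Bigl(\sum_j\varphi(z_j)-\sum_j\chi(\mu_j/r)\Bigr)=\frac1{2\pi}\int s_r\Delta\varphi\longrightarrow\frac1{2\pi}\int s\,\Delta\varphi.$$
The integrand defining $s$ is $\log|1-k^2|$ plus a harmonic polynomial in $z$. So by (2.7) the last limit is
$$\int_{\gamma<1}\chi\Bigl(\frac{|\xi|}{\sqrt{1-\gamma^2}}\Bigr)d\sigma-\int\chi(|\xi|)d\sigma=-2\tau_2\int_0^\infty\chi(t)\,d(t^{d-1}).$$
Finally, in the sector $|\arg z|\le\theta$ the difference $\varphi(z)-\chi(\Re z)$ has compact support and is ${\cal O}(y^2)$. The limit in (3.12) is carried by $\{y=0\}$, so the sum of this difference over the $z_j$ in the sector is $o(r^{d-1})$. This proves (1.8).
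\eproof

\section{Analysis of the slowly decaying modes}

In this section we assume (1.9). We first recall the standard facts about the billiard flow (see \cite{CFS}, Chapter 6). The lines which meet $\Sigma$ or are tangent to $\Gamma\setminus\Sigma$ form a null set, and the billiard map preserves $dS\,d\xi$. Together with Poincar\'e recurrence, this shows that almost every trajectory is defined for all times and has only transversal reflections, all outside $\Sigma$ and finitely many in bounded time. In flow coordinates the Liouville measure $dx\,d\omega$ equals $dt\,dS\,d\xi$, whence $\langle a_T\rangle=\alpha$. By Birkhoff's theorem, $a_T\to a_\infty$ in $L^1$.

Let
$${\cal H}=\{(\nabla u,v):u\in H^1(\Omega),\ v\in L^2(\Omega)\}$$
be the energy space. Extending by zero, we regard it as a closed subspace of $L^2(\R^d;\C^{d+1})$. The wave equation defines a contraction semigroup $e^{it{\cal A}}$ on ${\cal H}$, where
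$${\cal A}(\nabla u,v)=-i\bigl(\nabla v,-Hu-b^*bv\bigr)$$
on the domain $\{v\in H^1(\Omega),\ Hu+b^*bv\in L^2(\Omega)\}$. This is the usual linearization of $P(\lambda)$, so the non-zero eigenvalues of ${\cal A}$ are the $\lambda_j$, with the same algebraic multiplicities. For $\gamma=0$ we get a self-adjoint operator ${\cal A}_0$ with eigenvalues $\pm\mu_j$. Put $B(\nabla u,v)=bv$. Directly from the definition, for $f\in D({\cal A})$ and $f_0\in D({\cal A}_0)$,
$$\Im({\cal A}f,f)=\|Bf\|^2,\qquad({\cal A}f,f_0)-(f,{\cal A}_0f_0)=i(Bf,Bf_0).\eqno{(4.1)}$$

Fix $\beta>0$, $T>0$ and $0<\varepsilon<1$. Let $E$ be the sum of the generalized eigenspaces of ${\cal A}$ for the $\lambda_j\in\Lambda(r)$ with $\Im\lambda_j<\beta$. By (1.5), $\dim E={\cal O}(r^d)$. Choose an orthonormal basis $\{e_j\}$ of $E$ in which ${\cal A}|_E$ is triangular, with diagonal entries $\lambda_j$. Let $\Pi$ be the spectral projection of ${\cal A}_0$ for the interval $[-\varepsilon r,(1+\varepsilon)r]$.

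\begin{lemma}
We have $\|(I-\Pi)e_j\|\le C_{\beta,\varepsilon}r^{-1/4}$ for all $j$.
\end{lemma}

{\it Proof.} Write $\lambda_j=t+iy$ and $\zeta=t-ir$. Set $f=({\cal A}-\zeta)^{-1}e_j$ and $f_0=({\cal A}_0-\bar\zeta)^{-1}e_j$. By triangularity $(f,e_j)=-i/(r+y)$, and in particular $\|f\|\ge1/(r+y)$. By (4.1),
$$\|Bf\|^2+r\|f\|^2=\Im(e_j,f)=\frac1{r+y}.$$
Hence $\|Bf\|^2\le y/(r+y)^2\le\beta r^{-2}$. Also $\|f_0\|\le1/r$ and $\|{\cal A}_0f_0\|\le3$, so $\|Bf_0\|^2\le C/r$ by (2.1). The second identity in (4.1) now gives
$$\bigl(({\cal A}_0-\zeta)^{-1}e_j,e_j\bigr)=(f,e_j)+i(Bf,Bf_0)=-\frac ir+{\cal O}(r^{-3/2}).$$
Let $m_j$ be the spectral measure of ${\cal A}_0$ for the vector $e_j$. Taking imaginary parts, we obtain
$$\int\frac{(\mu-t)^2}{(\mu-t)^2+r^2}\,dm_j(\mu)={\cal O}(r^{-1/2}).$$
Since $0\le t\le r$, the lemma follows.
\eproof

Let ${\cal X}=\Omega\times\{\eta\in\R^d:0<|\eta|<1\}$. For $\rho=(x,\eta)\in{\cal X}$ consider the coherent state
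$$\phi_\rho(x')=(r/\pi)^{d/4}\exp\bigl(ir\eta\cdot(x'-x)-r|x'-x|^2/2\bigr).$$
Let $f_\rho$ be the orthogonal projection onto ${\cal H}$ of $2^{-1/2}(\eta/|\eta|,1)\phi_\rho$. Then $\|f_\rho\|\le1$. The resolution of the identity by coherent states, applied to each component, shows that the operator
$$\Phi=\Bigl(\frac r{2\pi}\Bigr)^d\int_{\cal X}(\,\cdot\,,f_\rho)f_\rho\,d\rho$$
satisfies $0\le\Phi\le I$ on ${\cal H}$.

\begin{lemma}
For almost every $\rho=(x,\eta)\in{\cal X}$ we have, as $r\to\infty$,
$$\|\Pi f_\rho\|\to1,\qquad\|e^{iT{\cal A}}f_\rho\|\to\exp\bigl(-Ta_T(x,-\eta/|\eta|)\bigr).\eqno{(4.2)}$$
\end{lemma}

{\it Proof.} Let $\chi\in C_0^\infty(\Omega)$ equal $1$ near $x$. Put $u=(i\sqrt2\,r|\eta|)^{-1}\chi\phi_\rho$ and $f=(\nabla u,ir|\eta|u)$. A direct computation gives
$$\|f_\rho-f\|\to0,\qquad\|f\|\to1,\qquad\|({\cal A}_0-r|\eta|)f\|={\cal O}(r^{1/2}).$$
This proves the first assertion.

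For almost every $\rho$, the trajectory issued from $(x,-\eta/|\eta|)$ has finitely many reflections in $[0,T]$, all transversal and outside $\Sigma$, and it lies in $\Omega$ at time $T$. We use Ralston's construction of Gaussian beams \cite{Ra}, which gives the following. For any $M$, along each segment of the trajectory there is a beam
$$r^{\frac d4-1}e^{irS}\sum_{l=0}^{M'}r^{-l}c_l,$$
supported in a thin tube, which solves the wave equation up to ${\cal O}(r^{-M})$. Here $\Im S$ is comparable to the squared distance from the ray. The first beam can be given the energy data $f+o(1)$. At a transversal reflection one can make the incident and reflected phases $S^-$, $S^+$ agree on $\R\times\Gamma$ to any order at the point of reflection. One can also prescribe the jets at this point of the restrictions of the reflected amplitudes $c_l^+$ to $\R\times\Gamma$.

At the reflection $(x_i,\xi_i)$ we have $\partial_tS^\pm=|\eta|$ and $\partial_\nu S^\pm=\pm|\eta|\sqrt{1-|\xi_i|^2}$. The boundary condition for the sum of the two beams reads
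$$\sum_\pm(\partial_\nu S^\pm+\gamma\partial_tS^\pm)c_l^\pm=i\sum_\pm(\partial_\nu+\gamma\partial_t)c_{l-1}^\pm,\qquad c_{-1}^\pm=0.$$
The coefficient of $c_l^+$ does not vanish, since $\gamma\ge0$. So these equations determine the jets of the $c_l^+$ successively, and $c_0^+=R(x_i,\xi_i)c_0^-$ at the point of reflection.

We cut off each beam just beyond the reflections which end its segment, where its tube lies outside $\overline\Omega$. The sum of the beams then satisfies the boundary condition up to an error which is supported in $\Gamma\setminus\Sigma$ and is ${\cal O}(r^{-1})$ with any fixed number of derivatives. We remove this error by adding a function of the same size which vanishes on $\Gamma$ and has the required normal derivative. By Duhamel's formula for the contraction semigroup, $e^{iT{\cal A}}f_\rho$ differs by $o(1)$ from the data of the last beam at time $T$.

The phase of the last beam does not depend on $\gamma$. Its leading amplitude on the ray is $\prod_iR(x_i,\xi_i)$ times the one obtained for $\gamma=0$. For $\gamma=0$ the energy is conserved. Hence $\|e^{iT{\cal A}}f_\rho\|\to\prod_i|R(x_i,\xi_i)|$.
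\eproof

As in \cite{Sj}, we now compare the eigenvalues with time averages of the damping. We do this through the concavity argument behind the Berezin--Lieb inequalities, which needs only one wave packet at a time.

\begin{prop}
For every $d\ge2$ and $\beta>0$,
$$\limsup_{r\to\infty}r^{-d}\sum_{\lambda_j\in\Lambda(r)}(\beta-\Im\lambda_j)_+\le\tau_0\langle(\beta-a_\infty)_+\rangle.\eqno{(4.3)}$$
\end{prop}

{\it Proof.} Let $Q=e^{2T\beta}(e^{iT{\cal A}})^*e^{iT{\cal A}}$, and let $\Pi_E$ be the orthogonal projection onto $E$. Since $E$ is invariant under the semigroup,
$$2T\sum_{\lambda_j\in\Lambda(r)}(\beta-\Im\lambda_j)_+=\log\det\bigl(\Pi_EQ|_E\bigr)\le\tr\log(I+\Pi_EQ\Pi_E).\eqno{(4.4)}$$
By Lemma 4.1, $\|(I-\Pi)\Pi_E\|_1=o(r^d)$. The map $Y\mapsto\tr\log(I+Y)$ is Lipschitz in the trace norm on non-negative operators. So we may replace $Q$ by $\Pi Q\Pi$ on the right-hand side of (4.4), with an error $o(r^d)$. By the min-max principle we may then drop the factors $\Pi_E$. Thus the right-hand side is at most $\tr L+o(r^d)$, where
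$$L=\log(I+\Pi Q\Pi),\qquad0\le L\le C_T\Pi,\qquad C_T=\log(1+e^{2T\beta}).$$

Write $\tr L=\tr(L(I-\Phi))+\tr(L\Phi)$. The Weyl law for $H$ gives $\tr\Pi=(\varepsilon^d+(1+\varepsilon)^d)\tau_0r^d+o(r^d)$. By (4.2) and dominated convergence, $\tr(\Pi\Phi)=\tau_0r^d+o(r^d)$. Hence
$$\tr(L(I-\Phi))\le C_T\tr(\Pi(I-\Phi))\le CC_T\,\varepsilon r^d+o(r^d).$$
Since $\log(1+s)$ is concave and vanishes at $0$, Jensen's inequality gives
$$(Lf_\rho,f_\rho)\le\log\bigl(1+e^{2T\beta}\|e^{iT{\cal A}}\Pi f_\rho\|^2\bigr).$$
We integrate over ${\cal X}$ and use (4.2), dominated convergence and the bound $\log(1+e^s)\le s_++\log2$. This yields
$$\limsup_{r\to\infty}r^{-d}\tr(L\Phi)\le\tau_0\bigl(2T\langle(\beta-a_T)_+\rangle+\log2\bigr).$$
Insert these bounds in (4.4) and divide by $2T$. Letting first $\varepsilon\to0$ and then $T\to\infty$, we obtain (4.3).
\eproof

{\it Proof of Theorem $1.2$.} For the lower sign, (1.10) follows from (4.3) and (1.5), the case $\beta=0$ being trivial. By (1.6) the mean of $\Im\lambda_j-\beta$ over $\Lambda(r)$ tends to $\alpha-\beta=\langle a_\infty-\beta\rangle$. Since $s_+=s+s_-$, we get (1.10) for the upper sign as well.

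The right-hand side of (1.10) vanishes for the lower sign if $\beta={\rm ess\,inf}\,a_\infty$. It vanishes for the upper sign if $\beta={\rm ess\,sup}\,a_\infty<\infty$. Chebyshev's inequality then gives the second assertion. If the flow is ergodic, $a_\infty=\alpha$ almost everywhere, and (1.11) is the sum of the two inequalities (1.10) with $\beta=\alpha$.
\eproof

\end{document}
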